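\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\def\CC{\mathbb C}\def\KK{\mathbb K}\def\LL{\mathbb L}
\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cH{\mathcal H}\def\cS{\mathcal S}
\def\Ob{\mathcal Ob}\def\DT{\mathcal{DT}}\def\fm{\mathfrak m}\def\fa{\mathfrak a}
\def\slt{\mathfrak{sl}_2}\def\vol{\mathrm{vol}}\def\vir{\mathrm{vir}}
\def\nc#1{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\re}{Re}

\title{Bivector fields and zero dimensional Donaldson--Thomas invariants}
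\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Poincar\'e--Hopf formula for the zero dimensional Donaldson--Thomas invariants of all complex threefolds, compact or not, and we extend the MacMahon formula to every deformation quantization of an isolated zero of a Poisson threefold. The formula is enumerative: at a zero of multiplicity $\mu$, a quantization has at most $\mu$ irreducible representations of each dimension, and a very general one has exactly $\mu$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The invariants that Donaldson and Thomas \cite{DT,Th} attached to moduli of sheaves on a threefold are virtual counts, and it is seldom clear what they enumerate. The question arises already for Hilbert schemes of points, although there the numbers are known. This paper gives an answer in that case. The answer carries the theory over to open threefolds and to noncommutative ones.

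We first recall the numbers. For a compact complex threefold $X$, the Hilbert scheme $X^{[n]}$ of $n$ points has a virtual cycle of dimension zero. Put $M(q)=\prod_{d\ge1}(1-q^d)^{-d}$. Maulik, Nekrasov, Okounkov and Pandharipande \cite{MNOP} conjectured, and J.~Li \cite{Li} proved, that
\begin{equation}\label{li}
\sum_n\deg[X^{[n]}]^{\vir}q^n=M(-q)^{c_3(T_X\otimes K_X)}.
\end{equation}
In the algebraic category there are other proofs by Behrend and Fantechi \cite{BF} (for Calabi--Yau threefolds), by Levine and Pandharipande \cite{LP}, and recently by Behrend \cite{B2}. These proofs all rest on torus localization.

We read the right hand side differently. The exponent is $-c_3(\wedge^2T_X)$, which is minus the number of zeros of a bivector field. A Poisson bivector with a simple zero is modeled on $\slt^*$, and its quantization $U(\slt)$ has one irreducible representation of each dimension $d$. We shall see that this representation accounts for the factor $(1-(-q)^d)^d$ of $M(-q)^{-1}$.

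Let $X$ now be any complex threefold, and let $\pi$ be a continuous section of $\wedge^2T_X$ whose zero set is compact. Let $\ind\pi$ be its index, the signed number of zeros of a generic compactly supported perturbation. In Section~\ref{sloc} we use $\pi$ to localize the virtual cycles of the possibly noncompact spaces $X^{[n]}$. This gives a series $\DT_{X,\pi}(q)$.

\begin{theo}\label{A}
For every complex threefold $X$ and every continuous bivector field $\pi$ on $X$ with compact zero set,
$$\DT_{X,\pi}(q)=M(-q)^{-\ind\pi}.$$
\end{theo}

For compact $X$ this is \eqref{li}, and only the proof is new. It uses neither cobordism nor torus localization.

We next replace the bivector by a noncommutative algebra. A \emph{quantization} is a complete local $\CC[[\hbar]]$--algebra $A$ without $\hbar$--torsion such that $A/\hbar A=\CC[[x_1,x_2,x_3]]$. Any star product on a threefold gives one by completion at a point. The operation $\hbar^{-1}[\cdot,\cdot]$ induces a Poisson bracket on $A/\hbar A$. We say that $A$ quantizes an \emph{isolated zero of multiplicity} $\mu$ if
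$$\mu=\dim\CC[[x_1,x_2,x_3]]/(\{x_2,x_3\},\{x_3,x_1\},\{x_1,x_2\})$$
is finite and positive. Let $\KK$ be the algebraic closure of $\CC((\hbar))$. A \emph{representation} of $A$ of dimension $n$ is a $\CC[[\hbar]]$--algebra map $A\to\Mat_n(\KK)$ whose image is a finite $\CC[[\hbar]]$--module; equivalently, it preserves a lattice. We write $\Hilb^n(A)$ for the moduli space of such representations with a cyclic vector.

\begin{theo}\label{B}
Let $A$ be any quantization of an isolated zero of multiplicity $\mu$. Then $\Hilb^n(A)$ is a projective $\KK$--scheme with a symmetric obstruction theory, and
$$\sum_n\deg[\Hilb^n(A)]^{\vir}q^n=M(-q)^{-\mu}.$$
\end{theo}

The exponent here is an actual count.

\begin{theo}\label{C}
Let $A$ be any quantization of an isolated zero of multiplicity $\mu$.
\begin{enumerate}
\item For every $n$, the algebra $A$ has at most $\mu$ irreducible representations of dimension $n$.
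\item If all representations of $A$ are completely reducible, then it has exactly $\mu$ irreducible ones of each dimension.
\item There is a family $A_c$, $c\in\CC^3$, of quantizations of the same Poisson bracket, with $A_0=A$, such that the hypothesis of {\rm(2)} holds for very general $c$.
\end{enumerate}
\end{theo}

Thus the bound in (1) is attained for every Poisson structure with an isolated zero, in all dimensions at once. The method also applies when $\hbar$ is a number. Etingof and Ginzburg \cite{EG} construct noncommutative del Pezzo surfaces of types $E_6$, $E_7$, $E_8$ from the Jacobi algebras of the potentials
\begin{equation}\label{eg}
x_1x_2x_3-\tau\,x_2x_1x_3+f_1(x_1)+f_2(x_2)+f_3(x_3),
\end{equation}
where the polynomials $f_i$ have degrees $(3,3,3)$, $(4,4,2)$ or $(6,3,2)$.

\begin{theo}\label{D}
For very general $\tau,f_1,f_2,f_3$, the finite dimensional representations of the Jacobi algebra of \eqref{eg} are completely reducible. There are exactly $8$, $9$ or $10$ irreducible ones of each dimension, according to the type.
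\end{theo}

We believe that this count was anticipated by Etingof and Ginzburg, but we know of no earlier proof. We prove nothing here about nonzero curve classes, or about quantizations of zeros that are not isolated.

Several ideas in this paper come from elsewhere. Deforming the commuting equations to the relations of $\slt$ is the mass deformation of supersymmetric gauge theory; see Vafa and Witten \cite{VW}, Porrati and Rozenberg \cite{PR}, and Kac and Smilga \cite{KS}. Smooth sections of the obstruction sheaf are the tool of \cite{Li}. Cosections are due to Kiem and Li \cite{KL}, and those given by vector fields are used by Jiang and Thomas \cite{JT}. Cazzaniga, Morrison, Pym and Szendr\H oi \cite{CMPS} computed motivic invariants of some quantized threefolds, and noticed that the answers reflect the degeneracy of the Poisson structure. Smith \cite{Sm} and Jordan \cite{Jo} studied examples of algebras with a constant number of irreducible representations in each dimension. The general bound of Etingof and Schedler \cite{ES} is for Poisson varieties with finitely many symplectic leaves, which excludes threefolds.

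Here is an outline of the proofs. A holomorphic two-form defined near a subscheme $Z$ gives a linear function on the obstruction space at $Z$ that vanishes on the virtual normal cone. Patching forms that pair positively with $\pi$, we push the virtual cycle to the zeros of $\pi$. This reduces Theorem~\ref{A} to a single zero, where the Hilbert scheme deforms to that of $U(\slt)$, a union of products of Grassmannians. For Theorems~\ref{B} and~\ref{C} we first show that $A$ is defined by a potential. Adding a linear function to the potential splits the zero into $\mu$ simple zeros. A trace identity shows that no representation escapes in the process.

\subsection{Terminology}
Complex manifolds are Hausdorff and second countable. A function on a complex space is smooth if it is locally the restriction of a $C^\infty$ function under an embedding. Indices of the $x_i$ are read modulo $3$. Representations are finite dimensional and are counted up to isomorphism. Very general means outside countably many hypersurfaces.

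We put $\vol=dx_1\wedge dx_2\wedge dx_3$. A function $\phi$ defines the bivector $\pi_\phi$ with bracket $\{f,g\}\vol=d\phi\wedge df\wedge dg$. For a noncommutative polynomial or power series $W$, we write $\partial_iW$ for the cyclic derivative. The Jacobi algebra of $W$ has the relations $\partial_iW=0$. We shall use the identities $\sum_i[x_i,\partial_iW]=0$ and, for matrices $Y=(Y_1,Y_2,Y_3)$, $d\tr W(Y)=\sum_i\tr(\partial_iW(Y)\,dY_i)$.

\section{Obstruction sheaves and their cosections}

\subsection{Counting with smooth sections}
Let $X$ be a complex threefold. For $N\subset X$, let $N^{[n]}\subset X^{[n]}$ be the set of subschemes supported in $N$. It is compact when $N$ is, because the Hilbert--Chow map is proper.

We recall the following from \cite[Sections 3, 4, 5.1 and 7]{Li}. The space $X^{[n]}$ has a coherent obstruction sheaf $\Ob$, with fibers $\Ob_Z=\Ext^3(\cO_Z,I_Z)$. Each local presentation $\cO^r\twoheadrightarrow\Ob$ determines a cone cycle $C$ of pure dimension $r$ in the trivial bundle of rank $r$. These cycles pull back to one another under surjections of presentations. They are invariant under translation by holomorphic sections of the kernel of $\cO^r\to\Ob$. The sheaf and the cones are compatible with open embeddings of threefolds. For a disjoint union of threefolds they are given by direct sums and by products respectively.

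In particular, the fiber over $Z$ of the support $|C|$ is the preimage of a subset $C_Z\subset\Ob_Z$. A \emph{smooth section} of $\Ob$ is a section of $\Ob\otimes C^\infty$. It defines a closed set
$$D(s)=\{Z\mid s(Z)\in C_Z\}.$$

\begin{lemm}\label{count}
To each smooth section $s$ with $D(s)$ compact one can attach an integer $\#s$ with the following properties. It depends only on $s$ near $D(s)$. It is constant in a smooth family $s_t$ for which all $D(s_t)$ lie in one compact set. It is multiplicative under products. For compact $X$ it equals $\deg[X^{[n]}]^{\vir}$.
\end{lemm}

\begin{proof}
This is the construction of \cite[Sections 4.3 and 7]{Li}, which needs only the compactness of $D(s)$. In a presentation, lift $s$ to a smooth $\CC^r$--valued function $\tilde s$, and consider the map
$$|C|\longrightarrow\CC^r,\qquad (Z,e)\longmapsto e-\tilde s(Z).$$
Its zeros correspond to the points of $D(s)$. Call $s$ transverse if these zeros lie in the regular locus of $|C|$ and are nondegenerate. Each zero is then counted with its sign times the multiplicity of $C$.

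Two lifts differ by $\sum f_jk_j$, where the $f_j$ are smooth and the $k_j$ are holomorphic sections of the kernel. Translation by this sum preserves $|C|$, and on the regular locus it is a diffeomorphism isotopic to the identity. Enlarging the presentation multiplies the source and the target by the same vector space. So transversality and the local counts do not depend on choices.

Cover $D(s)$ by finitely many presentations, and add to $s$ small multiples of their basis sections, cut off by bump functions. The singular locus of $|C|$ has real dimension at most $2r-2$. By Sard's theorem almost all such perturbations are transverse, and we let $\#s$ be the total count for one of them. A generic path of sections also misses the singular locus, and it cuts out a compact oriented one-manifold. This proves that $\#s$ is well defined and homotopy invariant. The other assertions follow from the definition.
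\end{proof}

When there is a global presentation by a vector bundle, $\#s$ is the intersection number of $C$ with the graph of a lift of $s$. For algebraic data it is the degree of the refined intersection product \cite[Chapter 19]{Fu}.

\subsection{The affine model}\label{affine}
Let $P$ be the ring of polynomial functions on $\Mat_n^3$, and let $Q=P^{GL_n}$. The ring $Q$ is generated by finitely many traces of words \cite{Pr}. Let $U$ be the quotient by $GL_n$ of the set of triples $Y\in\Mat_n^3$ with a cyclic vector. It is nonsingular, and it is projective over $\Spec Q$. For a potential $W$, the critical scheme of $\tr W$ on $U$ is the Hilbert scheme of left ideals of codimension $n$ in the Jacobi algebra. In particular $H=(\CC^3)^{[n]}$ is the critical scheme of $w_0=\tr Y_1[Y_2,Y_3]$; see \cite{BBS}.

On any threefold, Serre duality gives
\begin{equation}\label{serre}
\Ob_Z^\vee=\Hom(I_Z,K_X\otimes\cO_Z).
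\end{equation}
On $\CC^3$ the form $\vol$ therefore identifies $\Ob$ with $\Omega_H$, and the obstruction theory is symmetric \cite{BF}. By a theorem of Behrend \cite[Section 4]{B1}, the cone cycle of a symmetric obstruction theory, in the presentation $\Omega_U|_H\to\Omega_H$, depends only on the subscheme $H\subset U$. Hence it is the cycle of the normal cone
\begin{equation}\label{cone}
C_{H/U}\subset T^*U,
\end{equation}
embedded by means of the section $dw_0$.

\subsection{Cosections from two-forms}
Let $\eta$ be a holomorphic two-form on an open set $V\subset X$. For $Z\in V^{[n]}$, the map $f\mapsto df\wedge\eta$ belongs to the right hand side of \eqref{serre}. We denote the resulting linear function on $\Ob_Z$ by $\sigma_\eta$.

If $V\subset\CC^3$ and $\eta=\iota_v\vol$, this map is $f\mapsto v(f)\vol$. So, with the appropriate sign in \eqref{serre}, $\sigma_\eta$ is the contraction of $\Omega_H$ with the vector field induced by $v$. Every finite subset of $X$ has a neighborhood that embeds in $\CC^3$. Thus $\sigma_\eta$ is always a holomorphic map $\Ob\to\cO$ on $V^{[n]}$.

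For a holomorphic function $\phi$, let $\tr\phi$ be the function on the Hilbert scheme given by the trace of $\phi$ on $\cO_Z$. Let $n_x$ be the length of $Z$ at $x$.

\begin{lemm}\label{cosec}
\begin{enumerate}
\item $\sigma_\eta$ vanishes on $C_Z$.
\item If $\eta$ is nonzero at some point of $Z$, then $\sigma_\eta$ is nonzero on $\Ob_Z$.
\item On open subsets of $\CC^3$ we have $\sigma_\eta(d\tr\phi)=\sum_xn_x\langle\eta,\pi_\phi\rangle(x)$ at $Z$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may work in $\CC^3$ and write $\eta=\iota_v\vol$. The value of $\sigma_\eta$ at $Z$ depends only on $\eta$ modulo $I_Z$, so for (1) we may take $\eta$ polynomial. Then (1) is the theorem of Kiem and Li that every cosection vanishes on the support of the cone \cite[Section 4]{KL}.

For (2), suppose $v(x)\ne0$ at a point $x$ of $Z$. Choose a germ $h$ at $x$ with $h(x)=0$ and $v(h)=1$. Some power of $h$ lies in the stalk $I_{Z,x}$. If $v(I_Z)\subset I_Z$, repeated differentiation gives $1\in I_{Z,x}$, which is false.

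For (3), the derivative of $\tr\phi$ along the flow of $v$ is $\tr v(\phi)$, and $v(\phi)=\langle\eta,\pi_\phi\rangle$.
\end{proof}

\section{Localized virtual cycles}\label{sloc}

\subsection{The definition}
Let $\pi$ be a continuous bivector field on $X$ with compact zero set. Choose a compact set $N\subset X$ whose interior contains the zeros. Call a holomorphic two-form $\eta$ on an open set $V$ \emph{positive} if $\re\langle\eta,\pi\rangle>0$ on $V\setminus N$.

Every finite subset of $X$ has a neighborhood with a positive form. Near a zero of $\pi$ we take $\eta=0$. Near any other point we take a suitable form with constant coefficients in a chart. These particular forms satisfy in addition
\begin{equation}\label{weak}
\re\langle\eta,\pi\rangle\ge0\quad\text{on all of }V.
\end{equation}

A \emph{positive cosection} is a sum $\sigma=\sum_j\rho_j\sigma_{\eta_j}$, where the $\eta_j$ are positive forms on open sets $V_j$ and $\{\rho_j\}$ is a smooth partition of unity on $X^{[n]}$ subordinate to the sets $V_j^{[n]}$. Positive cosections exist and form a convex set.

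At a point $Z$ we have $\sigma=\sigma_\eta$ with $\eta=\sum\rho_j(Z)\eta_j$, and this form is nonzero at the points of $Z$ outside $N$. By Lemma~\ref{cosec}, $\sigma$ vanishes on every $C_Z$, and it is nonzero on $\Ob_Z$ when $Z\notin N^{[n]}$.

We say that a smooth section $s$ is \emph{adapted} to $\sigma$ if $\re\sigma(s)\ge0$ everywhere and $\re\sigma(s)>0$ outside $N^{[n]}$. Then $D(s)\subset N^{[n]}$, so $D(s)$ is compact. Adapted sections exist. In a presentation with basis $e_1,\dots,e_r$ we take $\sum_i\overline{\sigma(e_i)}\,e_i$, and we patch these by a partition of unity.

\begin{defi}
We put $\DT_{X,\pi}(q)=1+\sum_{n\ge1}(\#s_n)\,q^n$, where $s_n$ is a section on $X^{[n]}$ adapted to a positive cosection.
\end{defi}

\begin{lemm}\label{props}
The series $\DT_{X,\pi}$ is independent of the choices. Moreover:
\begin{enumerate}
\item it does not change if $\pi$ is modified on a compact set;
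\item it does not change if $X$ is replaced by an open set containing the zeros of $\pi$;
\item it is multiplicative under finite disjoint unions;
\item for compact $X$ it is the left hand side of \eqref{li}.
\end{enumerate}
\end{lemm}

\begin{proof}
The sections adapted to a given $\sigma$ form a convex set. Two positive cosections are joined by a segment $\sigma_t$, and the formula above gives a smooth family $s_t$ adapted to $\sigma_t$. A choice made for $N$ remains valid for any larger $N$. So Lemma~\ref{count} gives the independence.

For (1), enlarge $N$ so that it contains the set where $\pi$ is modified. Positivity refers only to $\pi$ outside $N$. For (2), choose $N$ inside the open set and restrict $\sigma$ and $s$. For (3), the Hilbert scheme of $X_1\sqcup X_2$ is the disjoint union of the products $X_1^{[n_1]}\times X_2^{[n_2]}$. On such a product $\sigma_1+\sigma_2$ is positive, by means of the product partition of unity, and $s_1\oplus s_2$ is adapted to it. Finally, (4) is part of Lemma~\ref{count}.
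\end{proof}

\subsection{The contribution of a simple zero}
A nonsingular connected projective scheme with a symmetric obstruction theory has its cotangent bundle as obstruction bundle. Its virtual degree is therefore $(-1)^{\dim}$ times its Euler characteristic.

\begin{lemm}\label{grass}
Suppose that the representations of a Jacobi algebra are completely reducible, and that it has $\nu_d<\infty$ irreducible ones of dimension $d$. Then its Hilbert schemes are disjoint unions of products of Grassmannians. Their virtual degrees have the generating series
$$\prod_{d\ge1}(1-(-q)^d)^{d\nu_d}.$$
\end{lemm}

\begin{proof}
A first order deformation of a representation $V$ is an extension of $V$ by itself, so it is trivial. Hence the scheme of representations of dimension $n$ is a finite disjoint union of reduced orbits.

Write $V=\bigoplus_SS\otimes\CC^{k_S}$, with $S$ irreducible. By the density theorem, a vector is cyclic exactly when its component in each $S\otimes\CC^{k_S}$ has rank $k_S$. Dividing by $\operatorname{Aut}V=\prod GL_{k_S}$ gives $\prod_S\mathrm{Gr}(k_S,S)$. So each $S$ of dimension $d$ contributes the factor
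$$\sum_k(-1)^{k(d-k)}\binom dkq^{dk}=(1-(-q)^d)^d.\qedhere$$
\end{proof}

Let $\phi_+=\frac12(x_1^2+x_2^2+x_3^2)$ and $\pi_+=\pi_{\phi_+}$.

\begin{prop}\label{simple}
$\DT_{\CC^3,\pi_+}(q)=M(-q)^{-1}$.
\end{prop}

\begin{proof}
Let $N$ be any closed ball about the origin, and build $\sigma$ from forms satisfying \eqref{weak}. By Lemma~\ref{cosec}(3), the section $s=d\tr\phi_+$ is adapted to $\sigma$. Since $N$ is arbitrary, $D(s)$ lies over the origin of $\Spec Q$. The section $s$ lifts to $dw_1$, where $w_1=\frac12\tr\sum Y_i^2$. By \eqref{cone}, $\#s$ is the intersection number of $C_{H/U}$ with the graph $\Gamma$ of $dw_1$.

Let $G\subset T^*U\times\CC$ be the closure of the family of graphs of $t^{-1}dw_0$, $t\ne0$. It is flat over $\CC$, with central fiber $C_{H/U}$ \cite[Remark 5.1.1]{Fu}. For $t\ne0$ the intersection $G_t\cap\Gamma$ is the critical scheme of $w_0-tw_1$, given by
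$$[Y_{i+1},Y_{i+2}]=tY_i.$$
These equations say that $t^{-1}Y$ is a representation of $\mathfrak{so}_3\cong\slt$.

There are finitely many such representations $\rho$ of dimension $n$. So the image of $G\cap(\Gamma\times\CC)$ in $\Spec Q\times\CC$ lies in the union of the finitely many curves $t\mapsto([t\rho],t)$. Hence $G\cap(\Gamma\times\CC)$ is proper over $\CC$. By conservation of number \cite[Section 10.2]{Fu}, $\#s$ is the virtual degree of the Hilbert scheme of $U(\slt)$. Now apply Weyl's complete reducibility theorem and Lemma~\ref{grass}, with $\nu_d=1$.
\end{proof}

\section{Proof of the Poincar\'e--Hopf formula}

Let $\pi_-$ be obtained from $\pi_+$ by replacing the coefficient $x_1$ by $\bar x_1$. Then $\pi_\pm$ has a single zero, of index $\pm1$. Put $F_\pm=\DT_{\CC^3,\pi_\pm}$.

Let $(X,\pi)$ be as in Theorem~\ref{A}. By Lemma~\ref{props}(1) we may assume that $\pi$ has finitely many zeros, all nondegenerate. Maps between spheres are classified by their degree. So a further change, inside small coordinate balls about the zeros, makes $\pi$ equal to $\pi_+$ or $\pi_-$ near each center without creating new zeros. If there are $m_\pm$ zeros of the two kinds, parts (2) and (3) of the lemma give
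$$\DT_{X,\pi}=F_+^{m_+}F_-^{m_-}.$$

Next take a nonzero constant bivector on $\CC^3$. Its series is $1$, since we may choose $N=\emptyset$. It can be modified inside a ball so as to have one zero of each kind. Thus $F_+F_-=1$. By Proposition~\ref{simple},
$$\DT_{X,\pi}=F_+^{m_+-m_-}=M(-q)^{-\ind\pi}.$$
This proves Theorem~\ref{A}.

\section{Quantizations of an isolated zero}

In this section $\CC$ may be replaced by any algebraically closed field of characteristic zero. We shall use this freedom later.

\subsection{Potentials}
For $\Phi\in\CC\nc{x_1,x_2,x_3}[[\hbar]]$, let $A_\Phi$ be the quotient of this ring by the closed ideal generated by
\begin{equation}\label{rel}
r_i=[x_{i+1},x_{i+2}]-\hbar\,\partial_i\Phi .
\end{equation}
It is the completed Jacobi algebra of $x_1[x_2,x_3]-\hbar\Phi$. We write $\phi$ for the image of $\Phi$ in $\CC[[x_1,x_2,x_3]]$.

The aim of this subsection is to show that every quantization of an isolated zero has the form $A_\Phi$. Related results, under Calabi--Yau hypotheses, are in \cite{Do,EG,VdB}.

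\begin{lemm}\label{flat}
The algebra $A_\Phi$ is a quantization of $\pi_\phi$. If a quantization $A$ has elements $x_i$ that lift a system of coordinates and satisfy $r_i=0$, then $A\cong A_\Phi$.
\end{lemm}

\begin{proof}
Let $\Gamma$ be Ginzburg's differential graded algebra \cite{Gi}. It is the completed free $\CC[[\hbar]]$--algebra on $x_i$, $\xi_i$, $\theta$, of degrees $0,-1,-2$, with $d\xi_i=r_i$ and $d\theta=\sum[x_i,\xi_i]$. We have $H^0(\Gamma)=A_\Phi$. The reduction $\Gamma/\hbar\Gamma$ is the completion of the Koszul free resolution of the polynomial algebra, so $H^{-1}(\Gamma/\hbar\Gamma)=0$. By the long exact sequence, $\hbar$ is injective on $A_\Phi$. The bracket is read off from \eqref{rel}.

In the second assertion, the map $A_\Phi\to A$ is an isomorphism modulo $\hbar$, and it is onto by completeness. Since $A$ has no $\hbar$--torsion, its kernel $I$ satisfies $I=\hbar I$. So $I=0$.
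\end{proof}

The next lemma is known. Part (1) is the formal case of Malgrange's theorem \cite{Ma}, and part (2) is the relative Poincar\'e lemma. We include the short proofs.

\begin{lemm}\label{forms}
Let $\omega$ be a formal one-form in three variables with an isolated zero at the origin.
\begin{enumerate}
\item If $\omega\wedge d\omega=0$, then $\omega=u\,d\phi$ for a unit $u$.
\item If $\omega=d\phi$, and a one-form $\beta$ satisfies $d\phi\wedge d\beta=0$, then $\beta=dg+f\,d\phi$ for some $f$ and $g$.
\end{enumerate}
\end{lemm}

\begin{proof}
The coefficients of $\omega$ form a regular sequence. So a two-form $e$ with $\omega\wedge e=0$ can be written as $\omega\wedge\gamma$.

(1) We construct a power series $\omega_t$ with $\omega_0=\omega$ such that $E=d\omega_t-\omega_t\wedge\dot\omega_t$ vanishes. Suppose that $E=t^me+O(t^{m+1})$. Then $\omega\wedge e=0$. For $m=0$ this is the hypothesis, and for $m>0$ it follows from the identity
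$$\partial_t(\omega_t\wedge E)=dE+2\dot\omega_t\wedge E.$$
Write $e=\omega\wedge\gamma$ and add $t^{m+1}\gamma/(m+1)$ to $\omega_t$. This raises the order of $E$. In the limit, $dt+\omega_t$ is a nonsingular integrable form in four variables. Apply the formal Frobenius theorem and set $t=0$.

(2) Normalize $\phi(0)=0$. Starting from $\beta_0=\beta$, we solve $d\beta_j=d\phi\wedge\beta_{j+1}$ successively. This is possible because each equation implies $d\phi\wedge d\beta_{j+1}=0$. The form $\sum_j(t-\phi)^j\beta_j/j!$ is closed in the variables $x$, so it equals $d_xG(x,t)$ for some $G$. Substituting $t=\phi$ gives $\beta=d(G(x,\phi))-G_t(x,\phi)\,d\phi$.
\end{proof}

\begin{prop}\label{pot}
Every quantization $A$ of an isolated zero of multiplicity $\mu$ is isomorphic to some $A_\Phi$, where $\phi$ has an isolated critical point with Milnor number $\mu$.
\end{prop}

\begin{proof}
Write $\{f,g\}\vol=\omega\wedge df\wedge dg$. The Jacobi identity says that $\omega\wedge d\omega=0$, so $\omega=u\,d\phi$. Choose new coordinates whose volume form is $\vol/u$. Then the bivector is $\pi_\phi$, and $\mu$ is the Milnor number of $\phi$. Lift the coordinates to $x_i\in A$, and lift $\phi$ to a series $\Phi$. In $A$ we then have
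$$r_i=\hbar^{m+1}b_i$$
with $m=1$. We show how to increase $m$.

Let $\beta=\sum b_i\,dx_i$, reduced modulo $\hbar$. The identity $\sum[x_i,r_i]=0$ gives $\sum\{x_i,b_i\}=0$, that is, $d\phi\wedge d\beta=0$. So $\beta=dg+f\,d\phi$.

Now replace $x_i$ by $x_i+\hbar^mv_i$, and $\Phi$ by $\Phi+\hbar^m\Psi$. Modulo $\hbar$, this adds to $b_i$ the term
$$\{v_{i+1},x_{i+2}\}+\{x_{i+1},v_{i+2}\}-v(\partial_i\phi)-\partial_i\psi,$$
where $v=\sum v_i\,\partial/\partial x_i$ and $\psi$ is the commutative image of $\Psi$. Expanding the brackets shows that $\beta$ changes by
$$(\operatorname{div}v)\,d\phi-d(v(\phi)+\psi).$$
We choose $v$ and $\psi$ with $\operatorname{div}v=-f$ and $\psi=g-v(\phi)$. Then $\beta$ becomes zero, so $m$ increases. The corrections converge, and in the limit $r_i=0$. Lemma~\ref{flat} completes the proof.
\end{proof}

\subsection{Two lemmas on representations}
The first is the quantum form of Weinstein's formal linearization theorem \cite{We}.

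\begin{lemm}\label{levi}
Suppose that $\phi$ has a nondegenerate critical point at the origin. Then the representations of $A_\Phi$ are completely reducible, and there is exactly one irreducible representation of each dimension $n$. In a suitable basis it sends the $x_i$ into $\hbar\Mat_n(\CC[[\hbar]])$.
\end{lemm}

\begin{proof}
The maximal ideal $\fm$ of $A_\Phi$ is a Lie algebra under $\hbar^{-1}[\cdot,\cdot]$. Its powers are Lie ideals of finite codimension, and $\fm/(\fm^2+\hbar A_\Phi)\cong\slt$. By Levi's theorem, a lift of $\slt$ to $\fm/\fm^j$ lifts further to $\fm/\fm^{j+1}$. In the limit we get $x_i'\in\fm$ that lift coordinates and satisfy $[x'_{i+1},x'_{i+2}]=\hbar x_i'$. By Lemma~\ref{flat} these are defining relations.

So in any representation the elements $\hbar^{-1}x_i'$ give a representation of $\slt$ with the same invariant subspaces. Conversely, every representation of $\slt$ over $\KK$ is conjugate to one, $\rho$, defined over $\CC$. The matrices $\hbar\rho$ then define a representation of $A_\Phi$.
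\end{proof}

\begin{lemm}\label{trace}
Let $\cO$ be a complete discrete valuation ring whose residue field $\kappa$ is algebraically closed of characteristic zero. Let $h\ne0$ lie in its maximal ideal. Let $Y\in\Mat_n(\cO)^3$, let $E$ be the $\cO$--algebra generated by the $Y_i$, and suppose that
$$[Y_{i+1},Y_{i+2}]=hG_i,\qquad G_i\in E.$$
Then $E$ is a product of local rings, one for each $\cO$--algebra map $\chi\colon E\to\kappa$. For every such $\chi$ we have $\chi(G_i)=0$.
\end{lemm}

\begin{proof}
The ring $E/hE$ is commutative and Artinian, so it is a product of local rings indexed by the $\chi$. Lift its primitive idempotents to orthogonal idempotents $e_\chi\in E$. For $e=e_\chi$ we have $eE(1-e)\subset[e,E]\subset hE$. Hence $eE(1-e)=h\,eE(1-e)$, and this module vanishes by Nakayama's lemma. So does $(1-e)Ee$. Thus $e$ is central.

On the nonzero free module $e\cO^n$, the operator $hG_i$ is a commutator. So $G_i$ has trace zero there. The reduction of this trace is $\chi(G_i)$ times the rank.
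\end{proof}

\section{Counting representations}

By Proposition~\ref{pot} we may take $A=A_\Phi$. We perturb it over $B=\CC[[\hbar,a_1,a_2,a_3]]$ by setting
$$\Phi_a=\Phi+\textstyle\sum a_ix_i\in F=B\nc{x_1,x_2,x_3}.$$
In this section $r_i$ denotes the relation \eqref{rel} for $\Phi_a$. The algebra $A_c$ of Theorem~\ref{C} is obtained by substituting $a=\hbar c$. By Lemma~\ref{flat} it is a quantization of $\pi_\phi$.

\subsection{A finiteness property}
Fix $n$, and keep the notation $P,Q,U$ of Section~\ref{affine}. Let $T\subset\Mat_n(P)$ be the $Q$--algebra generated by the three generic matrices. It is a finite graded $Q$--module \cite{Pr}. Let $\hat Q=\prod_d(Q_d\otimes B)$ be the completion of $Q\otimes B$ at the origin. It is a complete noetherian local domain. A hat will denote base change from $Q$ to $\hat Q$.

The algebra $\hat T$ is local and finite over $\hat Q$, so all its ideals are closed. There is a continuous map $F\to\hat T$, so the $r_i$ become matrices with entries in $\hat P$. Let $\cR\subset\Spec\hat P[\hbar^{-1}]$ be their zero scheme. Let $\fa$ be the kernel of $\hat Q\to\cO(\cR)$.

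\begin{lemm}\label{finite}
The ring $\hat Q/\fa$ is finite over $B$.
\end{lemm}

\begin{proof}
Both rings are complete local, with residue field $\CC$. So it suffices to show that a prime $\mathfrak p$ of $\hat Q$ containing $\fa$, $\hbar$ and the $a_i$ is the maximal ideal.

The closure $\overline\cR$ of $\cR$ in $\Spec\hat P$ is $GL_n$--invariant. Its image in $\Spec\hat Q$ is therefore closed, and so it contains $\mathfrak p$. A point of $\overline\cR$ over $\mathfrak p$ is a specialization of a point of $\cR$. We realize this specialization by a map $\hat P\to\cO$, with $\cO$ as in Lemma~\ref{trace}. That lemma applies to the resulting triple $Y$, with $h=\hbar$ and with $G_i$ the image of $\partial_i\Phi_a$.

For each $\chi$, the composite $F\to\hat T\to E\to\kappa$ has closed kernel. This kernel contains the commutators, $\hbar$, the $a_i$ and the $\partial_i\Phi_a$. So the composite factors through the Artinian local ring $\CC[[x]]/(\partial_i\phi)$, and $\chi(Y_i)=0$. Thus the $Y_i$ lie in the radical of $E$, and the traces of all nonempty words vanish in $\kappa$. Hence $\mathfrak p$ is maximal.
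\end{proof}

Let $R$ be a noetherian commutative $B[\hbar^{-1}]$--algebra. Call $Y\in\Mat_n(R)^3$ \emph{small} if the algebra $B[Y]$ that it generates is finite over $B$ and has the $Y_i$ in its radical. Elements of $F$ can be evaluated at a small triple. A \emph{small solution} is a small triple with $r_i(Y)=0$. For $R=\KK$ and $a=\hbar c$, the small solutions are the representations of $A_c$.

\begin{lemm}\label{points}
The $R$--points of the $B$--scheme $\cR$ are the small solutions over $R$.
\end{lemm}

\begin{proof}
Given an $R$--point, the image of $\hat T$ in $\Mat_n(R)$ is local, and it is finite over $B$ by Lemma~\ref{finite}. So its triple $Y$ is small. By continuity, $Y$ determines the point, and the map from $F$ is evaluation at $Y$.

Conversely, let $Y$ be small. Every nonempty word in $Y$ satisfies a distinguished polynomial over $B$, that is, a monic one whose other coefficients are nonunits. Looking at eigenvalues, we see that its trace does so modulo each minimal prime of $R$. Hence it does so in $R$. The image $D$ of $Q\otimes B$ in $R$ is thus finite and local, with the traces in its maximal ideal. So $Q\otimes B\to D$ extends to $\hat Q$, and we get an $R$--point of $\Spec\hat P$. The two resulting maps $F\to D[Y]$ are continuous and agree on polynomials, so they are equal. The point therefore lies on $\cR$ if $r_i(Y)=0$.
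\end{proof}

\subsection{The generic fiber}
Let $k$ be an algebraic closure of the fraction field of $\CC[[a]]$. Let $\LL\supset B$ be the algebraic closure of $k((\hbar))$.

\begin{prop}\label{generic}
The small solutions over $\LL$ are completely reducible. There are exactly $\mu$ irreducible ones of each dimension.
\end{prop}

\begin{proof}
The substitution $a_i=-\partial_i\phi$ makes $\CC[[x]]$ a free $\CC[[a]]$--module of rank $\mu$. So there are exactly $\mu$ maps of $\CC[[a]]$--algebras $p\colon\CC[[x]]\to k$, and they are injective. We identify $p$ with the point $(p(x_i))\in k^3$. These points are the critical points of $\phi+\sum a_ix_i$. They are nondegenerate, because a finite extension of domains of characteristic zero is generically \'etale.

The ring $B'=p(\CC[[x]])[[\hbar]]\subset k[[\hbar]]$ is finite over $B$. The substitution $x=p+y$ gives a map
$$\tau_p\colon F\longrightarrow B'\nc{y}\subset k\nc{y}[[\hbar]]$$
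that commutes with cyclic derivatives. Lemma~\ref{levi} applies, over $k$, to the quantization $A^p=A_{\tau_p\Phi_a}$.

Let $Y$ be a small solution over $\LL$. It preserves a lattice, so we may assume that its entries lie in $\cO=k[[\hbar^{1/m}]]$. By Lemma~\ref{trace} it is a direct sum of small solutions for which $E$ is local. Consider one such summand, with character $\chi$. The map $F\to B[Y]\to k$ induced by $\chi$ has closed kernel, and it kills the commutators, $\hbar$ and the $\partial_i\Phi_a$. So it is one of the maps $p$.

Put $Y'=Y-p$. For $f\in F$ we have $f(Y)=(\tau_pf)(Y')$ in the finite local $B$--algebra $B'[Y]$. The terms of degree at least $j$ on the right have their sum in the ideal $(Y')^j$. The $Y_i'$ lie in the radical of $E$, so these ideals tend to zero $\hbar$--adically. Hence $f(Y)$ is also the $\hbar$--adic sum of $(\tau_pf)(Y')$, and $Y'$ is a representation of $A^p$. By Lemma~\ref{levi}, $Y$ is completely reducible, and an irreducible $Y$ is determined by $p$ and its dimension.

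Conversely, the irreducible representation of $A^p$ of dimension $n$ is given by a triple $Y'$ in $\hbar\Mat_n(k[[\hbar]])$. Taylor expansion about the scalar triple $p$ evaluates at $p+Y'$ every power series over $B$ in the matrix entries. This gives a map $\hat P\to k[[\hbar]]$, which defines an $\LL$--point of $\cR$. The $\mu$ solutions so obtained are distinct, since $\tr Y_i\equiv np(x_i)$ modulo $\hbar$.
\end{proof}

\subsection{Proof of Theorems \ref{B} and \ref{C}}

\begin{proof}[Proof of Theorem \ref{C}, parts {\rm(1)} and {\rm(3)}]
The irreducible triples form a principal $PGL_n$--bundle over a nonsingular open set $S\subset\Spec Q$, of dimension $e=\dim Q$. The one-form $\sum\tr(r_i\,dY_i)$ descends to a section of the pullback of $\Omega_S$ to $\hat S$. Let $\cS$ be its zero scheme in the locus $\hbar\ne0$. By Lemma~\ref{points}, the geometric points of $\cS$ are the isomorphism classes of irreducible small solutions.

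Locally $\cS$ is cut out by $e$ equations, and $\hat Q$ is a catenary local domain of dimension $e+4$. So the closure in $\Spec\hat Q$ of each component of $\cS$ has dimension at least $4$. By Lemma~\ref{finite} it is finite over $B$, and therefore it dominates $\Spec B$. Let $D$ be the coordinate ring of the reduced closure of $\cS$. Then $D$ is a finite torsion free $B$--algebra, and its generic fiber is that of $\cS_{\rm red}$. By Proposition~\ref{generic}, $D$ has rank $\mu$.

Distinct irreducible representations of $A$ of dimension $n$ give distinct $B$--algebra maps $D\to\KK$, where $a$ acts on $\KK$ by zero. Suppose there were $\mu+1$ of these maps. A general $\CC$--linear combination $\theta$ of generators of $D$ would take $\mu+1$ distinct values under them. But $B$ is normal, so the characteristic polynomial of $\theta$ on the generic fiber has coefficients in $B$. This polynomial is monic of degree $\mu$ and annihilates $\theta$. This contradiction proves (1).

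Over a dense open subset of $\Spec B$, the scheme $\Spec D$ is \'etale and is contained in $\cS$. By Lemma~\ref{finite}, $\cR$ is of finite type over $B$. The triples that are not completely reducible form a constructible subset of $\cR$. Its image in $\Spec B$ is constructible, and by Proposition~\ref{generic} it misses the generic point.

Hence there is a nonzero $\Delta_n\in B$ with the following property. Wherever $\Delta_n\ne0$, all small solutions of dimension $n$ are completely reducible, and exactly $\mu$ of them are irreducible. Now $\Delta_n(\hbar,\hbar c)\ne0$ as soon as the lowest homogeneous part of $\Delta_n$ is nonzero at $(1,c)$. This excludes one hypersurface of values of $c$ for each $n$, and proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} and of Theorem \ref{C}, part {\rm(2)}]
Let $w=\tr(Y_1[Y_2,Y_3]-\hbar\Phi_a)\in\hat Q$. Let $\cH\subset\hat U$ be the zero scheme of $dw=\sum\tr(r_i\,dY_i)$ in the locus $\hbar\ne0$. By Lemma~\ref{points} it is the moduli scheme of small solutions with a cyclic vector. Its fiber over $\KK$ at $a=0$ is $\Hilb^n(A)$. By Lemma~\ref{finite}, $\cH$ is projective over $B[\hbar^{-1}]$.

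We next replace $w$ by a polynomial. By Nakayama's lemma, $Q\otimes B\to\hat Q/\fa$ is onto; let $\fa_0$ be its kernel. Each ring $(Q\otimes B)/\fa_0^j$ is finite and local over $B$. So it is complete, and it equals $\hat Q/\fa^j$. Thus $\cH$ is also a closed subscheme of $U\times\Spec B[\hbar^{-1}]$, with the same infinitesimal neighborhoods.

Choose $w'\in Q\otimes B$ with $w-w'\in\fa^3$. Then $dw'$ and $dw$ agree modulo the square of the ideal of $\cH$. By Nakayama's lemma again, $\cH$ is open and closed in the relative critical scheme of $w'$. Its fibers therefore carry symmetric obstruction theories. Their virtual degrees depend only on the fibers as schemes \cite{B1}. All the data descend to a finitely generated subring of $B[\hbar^{-1}]$, so by conservation of number the virtual degree is the same for every geometric fiber.

We compute it over $\LL$. The proof of Lemma~\ref{grass} applies to small solutions, because by Lemma~\ref{points} a first order deformation of one is a small solution of twice the dimension. Proposition~\ref{generic} gives $\nu_d=\mu$, and the series is $M(-q)^{-\mu}$. This proves Theorem~\ref{B}.

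Finally, suppose that the representations of $A$ are completely reducible. Its numbers $\nu_d$ are finite by part (1). Lemma~\ref{grass} and Theorem~\ref{B} give
$$\prod_d(1-(-q)^d)^{d\nu_d}=\prod_d(1-(-q)^d)^{d\mu}.$$
Hence $\nu_d=\mu$ for all $d$.
\end{proof}

\section{The case of noncommutative del Pezzo surfaces}

For a polynomial potential we can make the parameter a complex number. The new point is to exclude representations that come from infinity. Give the $x_i$ positive integer weights $e_i$.

\begin{theo}\label{poly}
Let $\Phi\in\CC\langle x_1,x_2,x_3\rangle$ have weighted degree $d\le e_1+e_2+e_3$, and let $\phi$ be its commutative image. Suppose that the part $\phi_d$ of degree $d$ has no critical point outside the origin, and that $\phi$ has $\mu$ critical points, all nondegenerate. Then for all $t\in\CC$ outside a countable set, the algebra with relations
$$[x_{i+1},x_{i+2}]=t\,\partial_i\Phi$$
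has only completely reducible representations, and it has exactly $\mu$ irreducible ones of each dimension.
\end{theo}

\begin{proof}
For each dimension $n$, the assertion is a constructible condition on $t$. So it suffices to prove it over $\KK$, with $t=\hbar$.

An irreducible triple preserves a lattice if the traces of all its words are integral over $\CC[[\hbar]]$. Indeed, by Burnside's theorem some $n^2$ words form a basis of the matrix algebra. All words then lie in the lattice dual to this basis under the trace form.

Let $Y$ be an irreducible solution, and suppose that some trace has a pole. The ring $Q$ has finitely many homogeneous generators. So there is a positive rational power $u$ of $\hbar$ such that, for $Y_i'=u^{e_i}Y_i$, all traces are integral and the trace of some nonempty word is a unit. We may then assume that $Y'$ has integral entries. It satisfies
$$[Y'_{i+1},Y'_{i+2}]=\hbar\,u^{e_1+e_2+e_3-d}\,\partial_i\Phi^u(Y'),\qquad
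\Phi^u=u^d\Phi(u^{-e_1}x_1,u^{-e_2}x_2,u^{-e_3}x_3).$$
The coefficients of $\Phi^u$ are integral, and its commutative image reduces to $\phi_d$. By Lemma~\ref{trace}, every character $\chi$ gives a critical point of $\phi_d$, so $\chi(Y'_i)=0$. Then no trace of a nonempty word is a unit, which is a contradiction.

Thus every irreducible solution preserves a lattice. So does every solution, as we see by putting it in block triangular form and rescaling the blocks. By Lemma~\ref{trace}, a solution splits into representations of the quantizations obtained by completing at the $\mu$ critical points of $\phi$. Conversely, each such representation is a solution. The theorem now follows from Lemma~\ref{levi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Take the weights $(1,1,1)$, $(1,1,2)$ or $(1,2,3)$, and let $d=e_1+e_2+e_3$. Up to cyclic equivalence, the potentials \eqref{eg} have the form $x_1[x_2,x_3]-\Phi$. Here $\Phi$ ranges over the vector space $V$ spanned by $x_2x_1x_3$ and the powers of the $x_i$ of weighted degree at most $d$.

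For general $\Phi\in V$, the polynomial $\phi_d$ has an isolated critical point. Since $V$ contains the linear functions, $\phi$ has only nondegenerate critical points. By the weighted B\'ezout theorem their number is $\prod(d/e_i-1)$, which is $8$, $9$ or $10$.

For each $n$, the set of $\Phi\in V$ for which the conclusion holds in dimension $n$ is constructible. By Theorem~\ref{poly} it is Zariski dense in a general line through the origin. So it is dense in $V$, and it contains a nonempty Zariski open set. Intersecting these open sets over all $n$ proves the theorem.
\end{proof}

\begin{thebibliography}{MNOP}

\bibitem[B1]{B1} K. Behrend, \emph{Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. 170 (2009).

\bibitem[B2]{B2} K. Behrend, \emph{A Pardon algebra for zero-cycles}, arXiv:2604.05534.

\bibitem[BBS]{BBS} K. Behrend, J. Bryan, B. Szendr\H oi, \emph{Motivic degree zero Donaldson--Thomas invariants}, Invent. Math. 192 (2013).

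\bibitem[BF]{BF} K. Behrend, B. Fantechi, \emph{Symmetric obstruction theories and Hilbert schemes of points on threefolds}, Algebra Number Theory 2 (2008).

\bibitem[CMPS]{CMPS} A. Cazzaniga, A. Morrison, B. Pym, B. Szendr\H oi, \emph{Motivic Donaldson--Thomas invariants of some quantized threefolds}, J. Noncommut. Geom. 11 (2017).

\bibitem[Do]{Do} V. Dolgushev, \emph{The Van den Bergh duality and the modular symmetry of a Poisson variety}, Selecta Math. 14 (2009).

\bibitem[DT]{DT} S. Donaldson, R. Thomas, \emph{Gauge theory in higher dimensions}, in: The Geometric Universe, Oxford Univ. Press (1998).

\bibitem[EG]{EG} P. Etingof, V. Ginzburg, \emph{Noncommutative del Pezzo surfaces and Calabi--Yau algebras}, J. Eur. Math. Soc. 12 (2010).

\bibitem[ES]{ES} P. Etingof, T. Schedler, \emph{Poisson traces, D-modules, and symplectic resolutions}, Lett. Math. Phys. 108 (2018).

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection Theory}, second edition, Springer (1998).

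\bibitem[Gi]{Gi} V. Ginzburg, \emph{Calabi--Yau algebras}, arXiv:math/0612139.

\bibitem[JT]{JT} Y. Jiang, R. Thomas, \emph{Virtual signed Euler characteristics}, J. Algebraic Geom. 26 (2017).

\bibitem[Jo]{Jo} D. Jordan, \emph{Finite-dimensional simple Poisson modules}, Algebr. Represent. Theory 13 (2010).

\bibitem[KS]{KS} V. Kac, A. Smilga, \emph{Normalized vacuum states in $N=4$ supersymmetric Yang--Mills quantum mechanics with any gauge group}, Nuclear Phys. B 571 (2000).

\bibitem[KL]{KL} Y.-H. Kiem, J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).

\bibitem[LP]{LP} M. Levine, R. Pandharipande, \emph{Algebraic cobordism revisited}, Invent. Math. 176 (2009).

\bibitem[Li]{Li} J. Li, \emph{Zero dimensional Donaldson--Thomas invariants of threefolds}, Geom. Topol. 10 (2006), 2117--2171.

\bibitem[Ma]{Ma} B. Malgrange, \emph{Frobenius avec singularit\'es, I. Codimension un}, Publ. Math. IH\'ES 46 (1976).

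\bibitem[MNOP]{MNOP} D. Maulik, N. Nekrasov, A. Okounkov, R. Pandharipande, \emph{Gromov--Witten theory and Donaldson--Thomas theory, I, II}, Compos. Math. 142 (2006).

\bibitem[PR]{PR} M. Porrati, A. Rozenberg, \emph{Bound states at threshold in supersymmetric quantum mechanics}, Nuclear Phys. B 515 (1998).

\bibitem[Pr]{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem[Sm]{Sm} S. P. Smith, \emph{A class of algebras similar to the enveloping algebra of $\mathrm{sl}(2)$}, Trans. Amer. Math. Soc. 322 (1990).

\bibitem[Th]{Th} R. Thomas, \emph{A holomorphic Casson invariant for Calabi--Yau 3-folds, and bundles on K3 fibrations}, J. Differential Geom. 54 (2000).

\bibitem[VW]{VW} C. Vafa, E. Witten, \emph{A strong coupling test of S-duality}, Nuclear Phys. B 431 (1994).

\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Calabi--Yau algebras and superpotentials}, Selecta Math. 21 (2015).

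\bibitem[We]{We} A. Weinstein, \emph{The local structure of Poisson manifolds}, J. Differential Geom. 18 (1983).

\end{thebibliography}

\end{document}
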